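\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\Pic}{\operatorname{Pic}}
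\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ddc}{dd^c}

\title{The Moser--Trudinger inequality at the stability threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of K. Zhang, the Moser--Trudinger inequality on a polarized manifold holds for all exponents below the $\delta$-invariant and for none above it. We study the exponent $\delta$ itself. We show that the Moser--Trudinger constant is always comparable to the constant in a P\'olya type inequality between volume and transfinite diameter. From this we obtain the critical inequality for smooth pairs over $\Qbar$ under a numerical condition, which always holds for small cone angles. Over $\CC$ we disprove the critical inequality in every dimension $n\geq2$, for smooth volume forms. Its validity is not even invariant under $\Aut(\CC)$, so no algebraic stability notion characterizes the lower boundedness of twisted Ding functionals.
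\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Problems of Yau--Tian--Donaldson (YTD) type ask for an algebraic description of analytic properties of a polarized manifold $(X,L)$. For twisted K\"ahler--Einstein metrics the relevant analytic property is the Moser--Trudinger inequality
\begin{equation}\label{eq:MT}
\int_Xe^{-\lambda(\phi-E(\phi))}d\mu_\theta\leq C\quad\text{for all K\"ahler potentials }\phi,
\end{equation}
where $E$ is the Monge--Amp\`ere energy and $\mu_\theta$ is the measure attached to a klt current $\theta$. Its algebraic counterpart is the invariant $\delta=\delta(L;\theta)$ of Fujita--Odaka \cite{FO} and Blum--Jonsson \cite{BJ}. K. Zhang \cite{Zh} proved that \eqref{eq:MT} holds for $\lambda<\delta$ and fails for $\lambda>\delta$. Darvas--Zhang \cite{DZ24,DZ26} have since extended this to all big classes on compact K\"ahler klt pairs.

These theorems leave one exponent undecided. We call \eqref{eq:MT} with $\lambda=\delta$ the \emph{critical inequality}. After rescaling $L$, it says that $\delta=1$ forces the twisted Ding functional to be bounded below, so it is the semistable counterpart of Zhang's uniform YTD theorem. For $\theta=0$ it holds on every curve, by Fontana \cite{Fon}, and for $L=-K_X$ on every Fano manifold with $\delta=1$, by C. Li \cite{Li}. In this article we show that in general the answer depends on arithmetic.

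\begin{maintheorem}\leavevmode
\begin{enumerate}
\item Let $X$ be a projective manifold, $L$ an ample line bundle and $D$ a smooth prime divisor, all defined over $\Qbar$. Then the critical inequality holds for $\theta=(1-\beta)[D]$ whenever $\beta\in(0,1]$ lies below an explicit positive threshold.
\item For every $n\geq2$ there is a polarized $n$-fold on which the critical inequality with $\theta=0$ fails, although it holds on a conjugate of this manifold under $\Aut(\CC)$.
\end{enumerate}
\end{maintheorem}

The failure in (2) can be made to exceed any prescribed sublinear function of the energy. The proof has three parts:
\begin{itemize}
\item a reformulation of \eqref{eq:MT}, valid for every exponent, as an inequality between the measure and the transfinite diameter of compact sets;
\item a Liouville type lower bound for the transfinite diameter of thin tubes around a divisor;
\item a family of polarized surfaces in which $\delta$ drops on a dense set of parameters, to which we apply Baire's theorem, as in Cremer's construction of non-linearizable germs.
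\end{itemize}

Each part has antecedents. The first follows Maz'ya's principle that Sobolev type inequalities are equivalent to capacity inequalities; for the Monge--Amp\`ere capacity in domains see \cite{BerBer,GKY,DWZ}. The second uses the determinant formula of Berman--Boucksom \cite{BB}, together with the idea of reading off leading Taylor coefficients and applying the product formula, which underlies the Chebyshev transforms of Witt Nystr\"om \cite{WN} and Yuan \cite{Yuan}. The third is modelled on Lesieutre's example \cite{Les} showing that nefness is not open for $\RR$-divisors, from which Pan--Shen \cite{PS} obtained volumes that jump on a Zariski dense set. By contrast, $\min\{1,\delta\}$ is constructible in families of Fano varieties \cite{BLX}. Finally, Tian--Zhang \cite{TZ} recently found a K-semistable toric surface whose K-energy is unbounded below. That example concerns the constant scalar curvature problem and rests on a different mechanism.

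\textbf{Organization.} Section \ref{sec:setup} contains the notation and the precise statements. The reformulation by transfinite diameter is proved in Section \ref{sec:polya}, and tubes are studied in Section \ref{sec:tubes}. The family is constructed in Section \ref{sec:family}. The proofs of Theorems \ref{thm:positive} and \ref{thm:family} are completed in Section \ref{sec:proof}.

\section{Setup and the main results}\label{sec:setup}

\subsection{Notation and definitions}

Let $X$ be a projective manifold of dimension $n$, and $L$ an ample line bundle with a smooth metric $h$ of curvature $\omega>0$. We write $V=\int_X\omega^n$ and $\omega_\phi=\omega+\ddc\phi$, where $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. Thus $\log|z|^2$ has Lelong number one. The space of smooth K\"ahler potentials is denoted by $\cH$. The energy $E$ is defined on bounded $\omega$-psh functions by $E(0)=0$ and
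\begin{equation}\label{eq:cocycle}
E(u)-E(v)=\frac1{(n+1)V}\sum_{i=0}^n\int_X(u-v)\,\omega_u^i\wedge\omega_v^{n-i}.
\end{equation}
It is increasing, continuous along decreasing sequences, and satisfies
\begin{equation}\label{eq:concave}
\frac1V\int_X(u-v)\,\omega_u^n\leq E(u)-E(v)\leq\frac1V\int_X(u-v)\,\omega_v^n.
\end{equation}

For a non-pluripolar compact set $K\subset X$ put
$$
V_K:=\big(\sup\{\phi\in\PSH(X,\omega)\mid\phi\leq0\text{ on }K\}\big)^*,\qquad e(K):=E(V_K).
$$
The function $V_K$ is bounded, nonnegative and $\omega$-psh. It vanishes on $K$ outside a pluripolar set, and $\omega_{V_K}^n$ is carried by $K$. See \cite{GZ} for all these facts. By \eqref{eq:BB} below, $\exp(-e(K))$ is the transfinite diameter of $K$. For a finite measure $\mu$ and $\lambda>0$ we set
$$
M_\lambda(\mu):=\sup_{\phi\in\cH}\int_Xe^{-\lambda(\phi-E(\phi))}d\mu,\qquad
P_\lambda(\mu):=\sup_K\ \mu(K)\,e^{\lambda e(K)}.
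$$

Let $D=\{\sigma=0\}$ be a smooth prime divisor, and fix a smooth metric on $\mathcal O(D)$ with $|\sigma|\leq1$. For $\beta\in(0,1]$ we consider
$$
\theta:=(1-\beta)[D],\qquad\mu_\theta:=|\sigma|^{2\beta-2}\omega^n.
$$
When $\theta=0$ we omit it from the notation. Recall that
$$
\delta(L;\theta):=\inf_F\frac{A_X(F)-(1-\beta)\ord_F(D)}{S_L(F)},\qquad S_L(F):=\frac1V\int_0^\infty\vol(L-\tau F)\,d\tau,
$$
where $F$ ranges over the prime divisors over $X$ and $A_X$ is the log discrepancy. The main theorem of \cite{Zh} states that
\begin{equation}\label{eq:zhang}
\delta(L;\theta)=\sup\{\lambda>0\mid M_\lambda(\mu_\theta)<\infty\}.
\end{equation}

\begin{definition}
The critical inequality holds for $(X,L,\theta)$ if $M_{\delta(L;\theta)}(\mu_\theta)<\infty$.
\end{definition}

We need one more invariant. For a big real divisor class $\xi$ on a projective manifold and a point $x$, let $T_\xi(x)<\infty$ be the supremum of $\mult_xG$ over effective $\RR$-divisors $G\equiv\xi$. This is the pseudoeffective threshold on the blow-up of $x$. It therefore bounds the Lelong number at $x$ of every closed positive current in $\xi$, and it is bounded uniformly in $x$.

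Let $T_L(D):=\sup\{\tau\mid L-\tau D\text{ is big}\}$. Let $N$ be the total space of the normal bundle of $D$, with zero section $D$, and let $p:\overline N=N\cup D_\infty\to D$ be its compactification as a $\PP^1$-bundle. The class $\xi_N:=p^*L+T_L(D)D_\infty$ is big, and we put
$$
\nu(L,D):=\max\Big\{\sup_{x\in X\setminus D}T_L(x),\ \sup_{x\in N\setminus D}T_{\xi_N}(x)\Big\}\in(0,\infty).
$$
The numbers $\delta(L;\theta)$, $S_L(D)$ and $\nu(L,D)$ are unchanged when $(X,L,D)$ is conjugated by an element of $\Aut(\CC)$, with $\beta$ fixed. We will also use that any two embeddings of a finitely generated field into $\CC$ differ by such an automorphism.

\subsection{Main results}

Our first result determines the Moser--Trudinger constant for every exponent, up to a factor depending only on the dimension.

\begin{theorem}\label{thm:polya}
Let $(X,\omega)$ be any compact K\"ahler manifold of dimension $n$, and $\mu$ a finite measure that does not charge pluripolar sets. Then for every $\lambda>0$,
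$$
P_\lambda(\mu)\leq M_\lambda(\mu)\leq2^{n+1}(n+1)\,P_\lambda(\mu).
$$
\end{theorem}

On $(\PP^1,\mathcal O(1))$, where $\delta=2$, the critical inequality thus corresponds to P\'olya's inequality $\operatorname{area}(K)\leq\pi\operatorname{cap}(K)^2$. Under a numerical condition it suffices to test the tubes
$$
U_t:=\{|\sigma|^2\leq e^{-t}\},\qquad t\geq0.
$$

\begin{theorem}\label{thm:positive}
Let $\theta=(1-\beta)[D]$ and assume that
\begin{equation}\label{eq:cond}
\beta\,\nu(L,D)<S_L(D).
\end{equation}
Then $\delta(L;\theta)=\beta/S_L(D)$, and the following statements hold.
\begin{enumerate}
\item The critical inequality is equivalent to
\begin{equation}\label{eq:tube}
\sup_{t\geq0}\big(e(U_t)-tS_L(D)\big)<\infty.
\end{equation}
\item It holds if $(X,L,D)$ is defined over $\Qbar$.
\item In general, let $(X,L,D)$ be defined over a finite extension $\Bbbk$ of a purely transcendental field $\QQ(y_1,\dots,y_d)$. There is a pluripolar set $\cP\subset\CC^d$ such that the critical inequality holds after base change along any embedding $\iota:\Bbbk\to\CC$ with $\iota(y)\notin\cP$.
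\end{enumerate}
\end{theorem}

Every $(X,L,D)$ satisfies \eqref{eq:cond} for small $\beta$. In that range the value of $\delta$ can also be found by the method of Abban--Zhuang \cite{AZ}. Examples with $\beta=1$ are given in Lemma \ref{lem:multiple}.

The exceptional set $\cP$ cannot be removed. We call a complex point of a variety over $\Qbar$ \emph{generic} if it lies in no proper subvariety defined over $\Qbar$. Generic points form a residual set of full measure. The words dense and residual refer to the Euclidean topology.

\begin{theorem}\label{thm:family}
For every $n\geq2$ there are a number $\delta_0>0$ and a smooth projective family $(X_s,L_s)_{s\in B}$ of $n$-folds with ample line bundles, defined over a number field and with $B$ smooth and connected, such that:
\begin{enumerate}
\item $\delta(L_s)=\delta_0$ for generic $s$, whereas $\delta(L_s)<\delta_0$ on a dense subset of $B$;
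\item the critical inequality holds for $(X_s,L_s)$ for Lebesgue almost every $s$;
\item for every continuous $\rho:[0,\infty)\to[0,\infty)$ with $\rho(t)=o(t)$ as $t\to\infty$, there is a residual set of generic $s$ for which
\begin{equation}\label{eq:Phi}
\sup_{\phi\in\cH(X_s)}\Big\{\log\int_{X_s}e^{-\delta_0(\phi-E(\phi))}\omega_s^n-\rho\big(\sup\phi-E(\phi)\big)\Big\}=+\infty.
\end{equation}
\end{enumerate}
Here $\omega_s\in c_1(L_s)$ is any smooth family of K\"ahler forms.
\end{theorem}

By \cite{Fon}, the restriction $n\geq2$ is necessary. Recall that the twisted Ding functionals with smooth twisting form are $\phi\mapsto-\log\int_Xe^{f-\phi}\omega^n-E(\phi)$, where $f\in C^\infty(X,\RR)$.

\begin{corollary}\label{cor:galois}
For every $n\geq2$ there are a projective $n$-fold $X$, an ample $\RR$-line bundle $L$ with $\delta(L)=1$, and $\gamma\in\Aut(\CC)$, such that these functionals are unbounded below on $(X,L)$ and bounded below on $(X^\gamma,L^\gamma)$.
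\end{corollary}

\section{Transfinite diameter}\label{sec:polya}

We compare a potential with the extremal functions of its sublevel sets. The next lemma says that it cannot be close to two of them at distant levels.

\begin{lemma}\label{lem:levels}
Let $\phi\in\cH$. For $s>\min\phi$ put $K_s:=\{\phi\leq s\}$ and $g(s):=e(K_s)+s-E(\phi)$. Then $g\geq0$ and
$$
|s-s'|\leq2^n(n+1)\big(g(s)+g(s')\big).
$$
\end{lemma}

\begin{proof}
The function $u_s:=V_{K_s}+s$ satisfies $u_s\geq\max\{\phi,s\}$. Hence $g(s)=E(u_s)-E(\phi)$ is a sum of nonnegative terms in \eqref{eq:cocycle}, and
$$
0\leq\frac1V\int_X(u_s-\phi)\,\omega_\phi^n\leq(n+1)g(s).
$$
Let $s<s'$ and $w:=(u_s+u_{s'})/2\geq\phi$. On $K_s$ we have $w-\phi\geq(s'-s)/2$. Moreover $\omega_w^n\geq2^{-n}\omega_{u_s}^n$, and $\omega_{u_s}^n$ has all its mass $V$ on $K_s$. So \eqref{eq:concave} gives
$$
\frac{s'-s}{2^{n+1}}\leq\frac1V\int_X(w-\phi)\,\omega_w^n\leq\frac1V\int_X(w-\phi)\,\omega_\phi^n\leq\frac{n+1}2\big(g(s)+g(s')\big).\qedhere
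$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polya}]
By Demailly's regularization theorem, $V_K$ is a decreasing limit of elements of $\cH$. Since $V_K=0$ $\mu$-almost everywhere on $K$, monotone convergence gives
$$
\mu(K)e^{\lambda e(K)}\leq\int_Xe^{-\lambda(V_K-E(V_K))}d\mu\leq M_\lambda(\mu).
$$
Conversely, for $\phi\in\cH$ we have
$$
\int_Xe^{-\lambda(\phi-E(\phi))}d\mu=\lambda\int_{\min\phi}^\infty e^{-\lambda(s-E(\phi))}\mu(K_s)\,ds\leq\lambda P_\lambda(\mu)\int_{\min\phi}^\infty e^{-\lambda g(s)}ds.
$$
The function $g$ is measurable because $g(s)-s$ is monotone. By Lemma \ref{lem:levels}, the set $\{g\leq a\}$ has diameter at most $2^{n+1}(n+1)a$. Therefore
$$
\lambda\int_{\min\phi}^\infty e^{-\lambda g(s)}ds=\lambda^2\int_0^\infty e^{-\lambda a}\,\big|\{g\leq a\}\big|\,da\leq2^{n+1}(n+1).\qedhere
$$
\end{proof}

\section{Tubes around a divisor}\label{sec:tubes}

In this section we abbreviate $S=S_L(D)$, $T=T_L(D)$ and $\nu=\nu(L,D)$.

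\subsection{Reduction to tubes}

We use the following consequence of Skoda's integrability theorem \cite{Sk} and the Demailly--Koll\'ar theorem \cite[Theorem 0.2]{DK}.
\begin{itemize}
\item[$(*)$] Suppose that psh functions $u_j$ converge to a psh function $u$ in $L^1_{loc}$, and that the Lelong numbers of $u$ on a compact set $K$ are at most $\nu$. Then $\limsup_j\int_Ke^{-au_j}<\infty$ for $0<a<1/\nu$.
\end{itemize}
Consider the shells $\Sigma_t:=\{e^{-t-1}\leq|\sigma|^2\leq e^{-t}\}$.

\begin{lemma}\label{lem:shell}
For $0<a<1/\nu$ there is $C>0$ such that
$$
\int_{\Sigma_t}e^{-a(\phi-\sup_{U_t}\phi)}\omega^n\leq Ce^{-t}\quad\text{for all }t\geq0\text{ and }\phi\in\PSH(X,\omega).
$$
\end{lemma}

\begin{proof}
Otherwise there are $t_j$ and $\phi_j$ with $\sup_{U_{t_j}}\phi_j=0$ and
\begin{equation}\label{eq:contra}
e^{t_j}\int_{\Sigma_{t_j}}e^{-a\phi_j}\omega^n\to\infty.
\end{equation}
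We pass to subsequences freely. If $t_j$ is bounded, so is $\sup_X\phi_j$, and we may assume that $\phi_j$ converges in $L^1$. The shells then stay in a compact subset of $X\setminus D$, so $(*)$ contradicts \eqref{eq:contra}. Hence we may assume that $t_j\to\infty$.

Choose finitely many charts $(z,w)\in\CC^{n-1}\times\CC$, each defined near $\{|z|\leq1,|w|\leq1\}$, in which $D=\{w=0\}$ and $\omega=\ddc\chi$. We arrange that the sets $\{|z|<1/2,\ w=0\}$ cover $D$.

\textbf{Step 1: a uniform slope bound.} In each chart, the function
$$
m_\phi(t):=\sup\{(\phi+\chi)(z,w)\mid|z|<1,\ |w|^2<e^{-t}\}
$$
is convex and nonincreasing. We claim that for every $\varepsilon\in(0,1)$ there is $t_\varepsilon>0$ with
$$
m_\phi(0)-m_\phi(t_\varepsilon)\leq(T+\varepsilon)t_\varepsilon\quad\text{for all }\phi\in\PSH(X,\omega).
$$
If not, convexity yields $\psi_i\in\PSH(X,\omega)$ with $\sup_X\psi_i=0$ and $m_{\psi_i}(t)\leq C-(T+\varepsilon)t$ for $t\in[0,i]$. An $L^1$ limit $\psi$ satisfies $\psi\leq(T+\varepsilon)\log|w|^2+C$ in the chart. By Siu's theorem $L-(T+\varepsilon)D$ is then pseudoeffective, which is impossible. This proves the claim. By convexity, every $m_\phi$ has slope at least $-(T+\varepsilon)$ on $[t_\varepsilon,\infty)$.

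\textbf{Step 2: rescaling.} Put $u_j(z,\zeta):=(\phi_j+\chi)(z,e^{-t_j/2}\zeta)$. For a fixed $c>0$, the part of the chart where $|w|^2<e^{-t-c}$ lies in $U_t$ for all $t$. Hence $m_{\phi_j}(t_j+c)\leq C$. By Step 1, on any compact subset of $\{|z|<1\}\times\CC$ and for large $j$,
\begin{equation}\label{eq:growth}
u_j(z,\zeta)\leq(T+\varepsilon)\log^+|\zeta|^2+C,
\end{equation}
with $C$ independent of $\varepsilon$ and of the compact set. So in each chart we may assume that $u_j$ either converges in $L^1_{loc}$ or tends to $-\infty$ locally uniformly.

The transition maps between the rescaled charts converge locally uniformly to those of $N$. Since $D$ is connected, the same alternative occurs in all charts. The maximum of $\phi_j$ on $U_{t_j}$ is zero, and is attained in some chart at a point with $|z|\leq1/2$ and $|\zeta|\leq C$. This excludes the second alternative. After subtracting $\chi(z,0)$, the limits glue to a $p^*(\omega|_D)$-psh function $\tilde\phi$ on $N$.

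By \eqref{eq:growth}, the function $\tilde\phi-T\log(1+\|\zeta\|^2)$ is bounded above, where $\|\cdot\|$ is a Hermitian metric on $N$. The form $\ddc\log(1+\|\zeta\|^2)$ on $N$ extends to a smooth representative of $c_1(D_\infty)$. Therefore $p^*(\omega|_D)+\ddc\tilde\phi$ extends to a closed positive current on $\overline N$ in the class $\xi_N$, and its Lelong numbers on $N\setminus D$ are at most $\nu$.

For large $j$ the rescaled shells are covered by the compact sets $\{|z|\leq1/2,\ C^{-1}\leq|\zeta|\leq C\}$, and the rescaling has Jacobian $e^{-t_j}$. So $(*)$ again contradicts \eqref{eq:contra}.
\end{proof}

\begin{proposition}\label{prop:criterion}
Assume \eqref{eq:cond} and put $\lambda:=\beta/S$. Then $M_\lambda(\mu_\theta)<\infty$ if and only if \eqref{eq:tube} holds.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:polya} we may replace $M_\lambda$ by $P_\lambda$. Since $\mu_\theta(U_t)\geq C^{-1}e^{-\beta t}$, finiteness of $P_\lambda(\mu_\theta)$ implies \eqref{eq:tube}.

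Conversely, assume \eqref{eq:tube}. By \eqref{eq:cond} we can fix $a\in(\lambda,1/\nu)$. Let $K$ be compact and non-pluripolar, and put $v_j:=\int_{K\cap\Sigma_j}\omega^n\leq Ce^{-j}$ for integers $j\geq0$. Suppose that $v_j>0$. If $\phi\in\PSH(X,\omega)$ and $\phi\leq0$ on $K$, then Lemma \ref{lem:shell} gives
$$
\phi\leq V_{U_j}+\sup_{U_j}\phi\leq V_{U_j}+\frac1a\log\frac{Ce^{-j}}{v_j}.
$$
The same bound holds for $V_K$. Applying $E$ and using \eqref{eq:tube}, we find
$$
v_j\leq Ce^{-j}\min\big\{1,e^{-a(e(K)-jS)}\big\},
$$
which is also true when $v_j=0$. The shells $\Sigma_j$ cover $X\setminus D$, and $\mu_\theta\leq Ce^{(1-\beta)j}\omega^n$ on $\Sigma_j$. As $\beta=\lambda S$, it follows that
$$
\mu_\theta(K)e^{\lambda e(K)}\leq C\sum_{j\geq0}e^{\lambda(e(K)-jS)}\min\big\{1,e^{-a(e(K)-jS)}\big\}\leq C\sum_{j\in\ZZ}e^{-c|e(K)-jS|},
$$
where $c=\min\{\lambda,a-\lambda\}>0$. The last sum is bounded independently of $K$.
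\end{proof}

\subsection{An arithmetic estimate}

Put $d_m:=h^0(X,mL)$. If $(s_i)$ is an $L^2(h^m,\omega^n)$-orthonormal basis of $H^0(X,mL)$ and $K$ is compact and non-pluripolar, then by \cite[Corollary A]{BB},
\begin{equation}\label{eq:BB}
\lim_{m\to\infty}\frac1{md_m}\log\sup_{x_1,\dots,x_{d_m}\in K}\big|\det\big(s_i(x_j)\big)\big|^2_{h^m}=-e(K).
\end{equation}
To bound $e(U_t)$ from above, it is thus enough to bound one Taylor coefficient of this determinant from below.

\begin{proposition}\label{prop:arith}
Let $(X,L,D)$ be defined over a finite extension $\Bbbk$ of a purely transcendental field $\QQ(y_1,\dots,y_d)$. There is a pluripolar set $\cP\subset\CC^d$, empty if $d=0$, such that \eqref{eq:tube} holds after base change along any $\iota:\Bbbk\to\CC$ with $\iota(y)\notin\cP$.
\end{proposition}

\begin{proof}
We may replace $\Bbbk$ by a finite extension, and $L$ by a multiple. So assume that $X\subset\PP^r_\Bbbk$, that $L=\mathcal O(1)$, and that the origin $x$ of an affine chart with coordinates $w=(w_1,\dots,w_r)$ lies on $D$. Let $R$ be the integral closure of $\ZZ[y]$ in $\Bbbk$.

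\textbf{Step 1: an integral determinant.} Choose polynomials $z_1,\dots,z_r\in\Bbbk[w]$ forming local coordinates centered at $x$, such that near $x$
$$
X=\{z_{n+1}=\dots=z_r=0\},\qquad D=X\cap\{z_1=0\}.
$$
After a linear change of $w$ we have $z=w+\Psi(w)$, where $\Psi$ vanishes to order two. Replacing $(w,z)$ by $(w/q,z/q)$ for a suitable $q\in\ZZ[y]\setminus\{0\}$, we may assume that $\Psi$ has coefficients in $R$. On $X$ we have $w=f(z_1,\dots,z_n)$, where the power series $f$ solves
$$
f=(z_1,\dots,z_n,0,\dots,0)-\Psi(f).
$$
By iteration, $f$ has coefficients in $R$.

For large $m$, choose a basis $s_1,\dots,s_{d_m}$ of $H^0(X,mL)$ consisting of monomials in $w$ of degree at most $m$. Their expansions $s_i=\sum_{\alpha\in\NN^n}c_{i\alpha}z^\alpha$ have coefficients in $R$. Let $\Lambda_m\subset\NN^n$ be the set of lexicographically smallest exponents of nonzero sections of $mL$. It has $d_m$ elements, and these satisfy $|\alpha|\leq Cm$ because the Okounkov body is bounded \cite{LM}. Moreover, by \cite{BJ},
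\begin{equation}\label{eq:weights}
\sum_{\alpha\in\Lambda_m}\alpha_1=\sum_{j\geq1}h^0(mL-jD)=md_m\big(S+o(1)\big).
\end{equation}
Put
$$
\Delta_m:=\det(c_{i\alpha})_{1\leq i\leq d_m,\ \alpha\in\Lambda_m}\in R.
$$
A basis with distinct leading exponents makes this matrix triangular with nonzero diagonal, so $\Delta_m\neq0$.

\textbf{Step 2: a lower bound for $\Delta_m$.} Consider all embeddings $\iota$ for which $\iota(y)$ lies in a fixed bounded set. The coefficients of $\iota\Psi$ are uniformly bounded, since those of $\Psi$ are integral over $\ZZ[y]$. By the inverse function theorem, the components of $\iota f$ converge and are bounded by $1$ on a polydisc of fixed radius $c\in(0,1)$. Hence $|\iota c_{i\alpha}|\leq c^{-|\alpha|}$. Since $\log(d_m!)=o(md_m)$, we obtain
\begin{equation}\label{eq:upper}
|\iota\Delta_m|\leq C^{md_m},
\end{equation}
with $C$ independent of $m$ and of these $\iota$.

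The norm $p_m$ of $\Delta_m$ over $\QQ(y)$ is a nonzero element of $\ZZ[y]$. If $\eta\in\CC^d$ has algebraically independent coordinates, then
\begin{equation}\label{eq:norm}
p_m(\eta)=\prod_{\iota(y)=\eta}\iota\Delta_m.
\end{equation}
Such $\eta$ are dense, so by \eqref{eq:upper} the psh functions $u_m:=\frac1{md_m}\log|p_m|$ are locally uniformly bounded above on $\CC^d$. As $p_m$ has a nonzero integer coefficient, the maximum of $u_m$ on the unit torus is nonnegative. By Hartogs' lemma, $(\limsup u_m)^*\not\equiv-\infty$. Since negligible sets are pluripolar, so is
$$
\cP:=\big\{\limsup u_m=-\infty\big\}.
$$
If $d=0$ then $u_m\geq0$, and $\cP$ is empty. For $\iota(y)\notin\cP$, we conclude from \eqref{eq:upper} and \eqref{eq:norm} that
\begin{equation}\label{eq:lower}
|\iota\Delta_m|\geq C^{-md_m}\quad\text{for infinitely many }m.
\end{equation}

\textbf{Step 3: Cauchy's estimate.} Fix such an $\iota$ and work on the corresponding complex manifold. For a small $c>0$ and all $t\geq0$, the polydisc
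$$
\{|z_1|\leq ce^{-t/2},\ |z_2|\leq c,\dots,|z_n|\leq c\}
$$
lies in $U_t$. Write $\Lambda_m=\{\alpha^{(1)},\dots,\alpha^{(d_m)}\}$. By multilinearity, $\iota\Delta_m$ is the coefficient of $\prod_jz(x_j)^{\alpha^{(j)}}$ in $\det(s_i(x_j))$. Cauchy's estimate gives
\begin{equation}\label{eq:cauchy}
|\iota\Delta_m|^2\leq C^{md_m}\exp\Big(t\sum_{\alpha\in\Lambda_m}\alpha_1\Big)\sup_{U_t^{d_m}}\big|\det\big(s_i(x_j)\big)\big|^2_{h^m},
\end{equation}
with $C$ independent of $m$ and $t$. The monomials $s_i$ have $L^2$ norm at most $C^m$, so their Gram determinant is at most $C^{2md_m}$ by Hadamard's inequality. Hence \eqref{eq:cauchy} remains true, with a larger $C$, when an orthonormal basis is used on the right. Letting $m\to\infty$ along the sequence in \eqref{eq:lower}, and using \eqref{eq:BB} and \eqref{eq:weights}, we get $e(U_t)\leq tS+C$.
\end{proof}

\section{A family with jumping $\delta$-invariant}\label{sec:family}

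We now construct a family in which \eqref{eq:cond} holds with $\beta=1$ at generic parameters, while $S_L(D)$ jumps on a dense set. A multiple fibre gives the first property. The second comes from $(-2)$-classes on a rational surface.

\subsection{Multiple fibres}

\begin{lemma}\label{lem:multiple}
Let $X$ be a smooth projective surface fibred over a curve, with connected fibres of class $F$. Suppose that one fibre is $\ell D$ with $D$ smooth, that every other fibre has multiplicity at most $\kappa$ at each of its points, and that $\ell>2\kappa$. Let $L_0$ be ample and $L_k:=L_0+kF$. Then for $k\gg1$ and every $n\geq2$, the triple
$$
\big(X\times\PP^{n-2},\ L_k\boxtimes\mathcal O(1),\ D\times\PP^{n-2}\big)
$$
satisfies \eqref{eq:cond} with $\beta=1$.
\end{lemma}

\begin{proof}
Put $d:=L_0\cdot F$. The constants $C$ below do not depend on $k$. Since $L_k-\tau F$ is ample for $\tau\leq k$,
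\begin{equation}\label{eq:Sk}
S_{L_k}(D)\geq\frac{\ell}{L_k^2}\int_0^k(L_k-\tau F)^2d\tau=\ell\,\frac{kL_0^2+k^2d}{L_0^2+2kd}\geq\frac{\ell k}2.
\end{equation}

Let $G\equiv L_k$ be effective, and let $F_x$ be the fibre through a point $x$. Write $G=G'+G''$, where $G''$ is supported on $F_x$ and $G'$ has no component in $F_x$. Then $\mult_xG'\leq G'\cdot F=d$. For each component $\Theta$ of $F_x$, both $G\cdot\Theta$ and $G'\cdot\Theta$ lie in $[0,d]$, so $|G''\cdot\Theta|\leq d$.

By Zariski's lemma, the intersection form on the components of $F_x$ has kernel $\RR F_x$. As only finitely many fibres are reducible, $G''$ differs from a multiple $aF_x$ by a divisor with uniformly bounded coefficients. From $G''\cdot L_0\leq L_k\cdot L_0$ we get $a\leq k+C$. Therefore
$$
T_{L_k}(D)\leq\ell(k+C),\qquad T_{L_k}(x)\leq\kappa k+C\quad\text{for }x\notin D.
$$

The normal bundle of $D$ has order exactly $\ell$ in $\Pic(D)$ \cite[Lemma III.8.3]{BHPV}. So the $\ell$-th power map defines a morphism $\overline N\to\PP^1$, whose fibre $\Theta$ through a point $x\in N\setminus D$ is smooth and connected, with $\Theta\equiv\ell D_\infty$. Write an effective divisor in the class $\xi_N$ as $a\Theta+G'$, where $G'$ does not contain $\Theta$. Intersecting with a fibre of $p$ gives $a\ell\leq T_{L_k}(D)$. Also $\mult_xG'\leq G'\cdot\Theta=\xi_N\cdot\Theta=d$. Thus $T_{\xi_N}(x)\leq k+C$, and altogether
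\begin{equation}\label{eq:nuk}
\nu(L_k,D)\leq\kappa k+C.
\end{equation}

By the K\"unneth formula, the product with $\PP^{n-2}$ leaves $S_{L_k}(D)$ and $T_{L_k}(D)$ unchanged. It increases $\nu$ by at most $1$. Indeed, let $\xi$ be a big rational class, and take affine coordinates $u$ centered at a point of $\PP^{n-2}$. A nonzero section of $m\xi\boxtimes\mathcal O(m)$ has the form $\sum_{|I|\leq m}s_Iu^I$, so its multiplicity at $(x,0)$ is at most $mT_\xi(x)+m$. The bound extends to real classes by continuity of pseudoeffective thresholds on the big cone. Since $\ell>2\kappa$, the lemma follows from \eqref{eq:Sk} and \eqref{eq:nuk}.
\end{proof}

\subsection{Ten points on a cubic}

Fix a smooth cubic $\Gamma\subset\PP^2$ over $\QQ$, with a rational flex as the origin of its group law. For $s=(s_1,\dots,s_{10})\in\Gamma^{10}$ with distinct entries, let $Z_s$ be the blow-up of $\PP^2$ at these points. We identify the groups $\Pic(Z_s)$ by means of the usual basis $H,E_1,\dots,E_{10}$. The strict transform of the cubic is again denoted by $\Gamma$. It is anticanonical, and $\Gamma^2=-1$.

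Let $\cC$ be the closure of the component of $\{v\mid v^2>0\}$ that contains $H$. It contains all effective classes of nonnegative square, and its interior consists of big classes. By the Hodge index theorem, two nonzero classes in $\cC$ have nonnegative intersection, which is positive if one of them lies in the interior. Put
$$
F:=H-E_1,\qquad F':=2H-E_2-E_3-E_4-E_5,\qquad Q:=F+2\Gamma,\qquad Q':=F'+2\Gamma.
$$
Then $F\cdot F'=F\cdot\Gamma=F'\cdot\Gamma=2$, and
$$
Q\cdot\Gamma=Q'\cdot\Gamma=0,\qquad Q^2=Q'^2=4,\qquad Q\cdot Q'=6.
$$
Let $\tau_0:=(3-\sqrt5)/2$, a root of $\tau^2-3\tau+1$, and set
$$
\xi:=Q'-\tau_0Q,\qquad\xi':=Q-\tau_0Q'.
$$
We have $\xi^2=\xi'^2=0$, $\xi\cdot\xi'=10\tau_0$ and $\xi\cdot F=6-4\tau_0>0$. In particular $\xi\in\cC$. Note also that
\begin{equation}\label{eq:decomp}
Q'-\tau F=\xi+2\tau_0\Gamma+(\tau_0-\tau)F.
\end{equation}

\begin{lemma}\label{lem:generic}
If $s$ is generic, then $Q'+F$ is ample on $Z_s$, and $\vol(Q'-\tau F)=0$ for $\tau>\tau_0$.
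\end{lemma}

\begin{proof}
Let $G\neq\Gamma$ be an irreducible curve. We claim that $G$ or $G+\Gamma$ lies in $\cC$. This is clear if $G^2\geq0$. Otherwise adjunction shows that $(G^2,G\cdot\Gamma)$ is $(-1,1)$ or $(-2,0)$. In the first case $(G+\Gamma)^2=0$. In the second case $G\sim dH-\sum m_iE_i$ is disjoint from $\Gamma$. This gives a nontrivial relation $\sum m_is_i=0$ in $\Gamma$, which is impossible for generic $s$.

By the claim, $\xi$ is nef and $Q'\cdot G>0$ for all $G\neq\Gamma$. Since $F$ is nef, $(Q'+F)\cdot\Gamma=2$ and $(Q'+F)^2=16$, the class $Q'+F$ is ample by Nakai's criterion. For $\tau>\tau_0$, \eqref{eq:decomp} gives $\xi\cdot(Q'-\tau F)<0$, so $Q'-\tau F$ is not pseudoeffective.
\end{proof}

\begin{lemma}\label{lem:resonant}
The set of $s$ for which $Q'-\tau_0F$ is big on $Z_s$ is dense in $\Gamma^{10}$.
\end{lemma}

\begin{proof}
Define an isometry $g$ of $\Pic(Z_s)\otimes\QQ$ by $g(Q)=Q'$, $g(Q')=3Q'-Q$, and $g=\mathrm{id}$ on $\{Q,Q'\}^\perp$. Then
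$$
g\Gamma=\Gamma,\qquad g\xi=\tau_0^{-1}\xi,\qquad g\xi'=\tau_0\xi'.
$$
The map $g$ preserves the sublattice generated by $Q$, $Q'$ and the integral classes orthogonal to them. This sublattice has finite index, and it has only finitely many overlattices of any given index. So some power $g^q$ with $q\geq1$ preserves $\Pic(Z_s)$.

The class $\alpha:=E_1-E_6$ satisfies $\alpha^2=-2$, $\alpha\cdot\Gamma=0$, $\alpha\cdot\xi=-\tau_0$ and $\alpha\cdot\xi'=1$. Hence the integral classes $\alpha_j:=g^{qj}\alpha=d_jH-\sum_im_{j,i}E_i$ satisfy
$$
\alpha_j^2=-2,\qquad\alpha_j\cdot\Gamma=0,\qquad\alpha_j\cdot\xi<0,\qquad\tau_0^{qj}\alpha_j\to\frac{\xi}{10\tau_0}.
$$
As $\xi\cdot F>0$ and $\xi\cdot E_{10}=2-2\tau_0>0$, both $\alpha_j\cdot F$ and $m_{j,10}$ tend to $+\infty$. We discard finitely many $j$ so that $\alpha_j\cdot F>0$ always holds.

The restriction of $\alpha_j$ to $\Gamma$ is trivial exactly when $\sum_im_{j,i}s_i=0$. For fixed $s_1,\dots,s_9$ and large $j$, the solutions $s_{10}$ form a translate of the $m_{j,10}$-torsion subgroup of $\Gamma$. So the parameters $s$ satisfying one of these equations are dense. Fix such an $s$ with distinct entries, and the corresponding $j$.

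We claim that $\alpha_j$ is effective on $Z_s$. Suppose not. Then $h^2(-\alpha_j)=h^0(\alpha_j-\Gamma)=0$ by Serre duality. Also $h^0(-\alpha_j)=0$ because $F$ is nef, and $\chi(-\alpha_j)=0$ by Riemann--Roch. So $h^1(\alpha_j-\Gamma)=h^1(-\alpha_j)=0$. But then $H^0(Z_s,\alpha_j)$ surjects onto $H^0(\Gamma,\mathcal O_\Gamma)\neq0$, a contradiction.

For small $\varepsilon>0$, the class $\xi-\varepsilon\alpha_j$ has square $-2\varepsilon\,\xi\cdot\alpha_j-2\varepsilon^2>0$ and meets $F$ positively. So it is big. By \eqref{eq:decomp}, the class
$$
Q'-\tau_0F=(\xi-\varepsilon\alpha_j)+\varepsilon\alpha_j+2\tau_0\Gamma
$$
is big as well.
\end{proof}

\subsection{A finite cover}

\begin{proposition}\label{prop:family}
For every $n\geq2$ there is a smooth projective family $(X_s,L_s,D_s)$ of polarized $n$-folds with smooth prime divisors, defined over a number field and parametrized by a nonempty Zariski open set $B\subset\Gamma^{10}$, with the following properties.
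\begin{enumerate}
\item For generic $s$, condition \eqref{eq:cond} holds with $\beta=1$, and $S_{L_s}(D_s)$ equals a constant $S_0$.
\item $S_{L_s}(D_s)>S_0$ on a dense subset of $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a generic $s$ and write $Z=Z_s$. The pencils $|F|$ and $|F'|$ define conic bundles $f,f':Z\to\PP^1$ over $\QQ(s)$. The fibres of $f$ are reduced and at worst nodal. Choose distinct $b_0,b_1,b_2\in\QQ$ and distinct $c_1,\dots,c_4\in\QQ$ such that the seven curves $f^{-1}(b_i)$ and $f'^{-1}(c_j)$ are smooth and meet transversally.

Let $Y\to\PP^1$ be the smooth $\ZZ/12$-cover with equation
$$
y^{12}=(x-b_0)^5(x-b_1)^3(x-b_2)^4.
$$
It is branched only over $b_0,b_1,b_2$, with ramification indices $12,4,3$. Let $W_0\to\PP^1$ be the double cover branched at the $c_j$, and let $W\to W_0$ be a connected \'etale $\ZZ/12$-cover of this elliptic curve. Using $(f,f')$, form
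$$
\tilde X:=Z\times_{\PP^1\times\PP^1}(Y\times W),\qquad X':=\tilde X/(\ZZ/12),
$$
where the group acts diagonally on $Y\times W$. By transversality $\tilde X$ is smooth. The action is free, since it is free on $W$. So $X'$ is smooth, and it has a finite map $\pi:X'\to Z$.

The fibre of $\tilde X\to Y$ at a point above $b$ is $f^{-1}(b)\times_{\PP^1}W$. For $b=b_i$, and hence also for general $b$, the map $f':f^{-1}(b)\to\PP^1$ is a double cover branched at two points different from the $c_j$. The fibre is then a smooth ramified double cover of $W$, so it is connected. As $\tilde X\to Y$ is flat, Stein factorization shows that all its fibres are connected. Thus $X'$ is connected and $f\circ\pi$ has connected fibres.

The fibres of $f\circ\pi$ over $b_0,b_1,b_2$ are smooth curves with multiplicities $12,4,3$. Write the first as $12D'$. Near any other fibre, $\pi$ is \'etale or of the form $(u,v)\mapsto(u,v^2)$, so that fibre has multiplicity at most $4$ at each point. By Lemma \ref{lem:generic}, $\pi^*(Q'+F)$ is ample. So Lemma \ref{lem:multiple} applies with $\ell=12$ and $\kappa=4$. For a fixed large $k$, the triple
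$$
X:=X'\times\PP^{n-2},\qquad L:=\pi^*(Q'+kF)\boxtimes\mathcal O(1),\qquad D:=D'\times\PP^{n-2}
$$
therefore satisfies \eqref{eq:cond} with $\beta=1$.

The construction is defined over the function field of $\Gamma^{10}$ over a number field. Hence it spreads out to a family $(X_s,L_s,D_s)$ over a Zariski open set $B$, together with finite surjections $\pi_s:X'_s\to Z_s$ such that $12D'_s\sim\pi_s^*F$. All generic members are conjugate under $\Aut(\CC)$, which proves (1).

Pullback by a finite map multiplies volumes by the degree. So for every $s\in B$,
$$
S_{L_s}(D_s)=\frac{12}{(Q'+kF)^2}\int_{-k}^\infty\vol_{Z_s}(Q'-\tau F)\,d\tau.
$$
By upper semicontinuity of $h^0$, the integrand is at least its value for generic $s$. The latter vanishes for $\tau>\tau_0$ by Lemma \ref{lem:generic}. For $s$ in the dense set of Lemma \ref{lem:resonant}, the integrand is positive in a neighborhood of $\tau_0$. This proves (2).
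\end{proof}

\section{Proving the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Testing with $D$ gives $\delta(L;\theta)\leq\beta/S_L(D)$. The triple $(X,L,D)$ is defined over a finitely generated field, so by Proposition \ref{prop:arith} it has a conjugate satisfying \eqref{eq:tube}. This conjugate still satisfies \eqref{eq:cond}. By Proposition \ref{prop:criterion} and \eqref{eq:zhang}, its $\delta$-invariant is at least $\beta/S_L(D)$. Since $\delta$ is invariant under conjugation, $\delta(L;\theta)=\beta/S_L(D)$.

Statement (1) is now Proposition \ref{prop:criterion}. Statements (2) and (3) follow from (1) and Proposition \ref{prop:arith}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Take the family of Proposition \ref{prop:family} and put $\delta_0:=1/S_0$. By Theorem \ref{thm:positive}, $\delta(L_s)=\delta_0$ for generic $s$. On a dense set we have $\delta(L_s)\leq1/S_{L_s}(D_s)<\delta_0$. This proves (1).

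Let $\Bbbk$ be the function field of $B$ over the number field of definition, with transcendence basis $y=(y_1,\dots,y_{10})$. Each generic $s$ defines an embedding $\Bbbk\to\CC$ sending $y$ to $y(s)$. The rational map $y:B\dashrightarrow\CC^{10}$ is generically finite, so the preimage of a pluripolar set has measure zero. Hence (2) follows from Theorem \ref{thm:positive}(3).

For (3), let $\Phi(s)$ denote the supremum in \eqref{eq:Phi}, for arbitrary $s\in B$. A K\"ahler potential on one fibre extends to a smooth function on the total space. Its restrictions to nearby fibres are K\"ahler potentials, and for them the expression in braces depends continuously on $s$. So $\Phi$ is lower semicontinuous.

We claim that $\Phi(s)<\infty$ implies $\delta(L_s)\geq\delta_0$. Fix $\lambda\in(0,\delta_0)$ and normalize potentials by $\sup\phi=0$. By \cite{Tian} there is $\alpha\in(0,\lambda)$ with $\int e^{-\alpha\phi}\omega_s^n\leq C$. Write $\lambda=c\delta_0+(1-c)\alpha$ with $c\in(0,1)$, and put $\varepsilon:=(1-c)\alpha/c$. Since $\rho(t)\leq\varepsilon t+C$, finiteness of $\Phi(s)$ gives
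$$
\int_{X_s}e^{-\delta_0\phi}\omega_s^n\leq Ce^{-(\delta_0+\varepsilon)E(\phi)}.
$$
By H\"older's inequality,
$$
\int_{X_s}e^{-\lambda\phi}\omega_s^n\leq Ce^{-c(\delta_0+\varepsilon)E(\phi)}=Ce^{-\lambda E(\phi)}.
$$
So $\delta(L_s)\geq\lambda$ by \eqref{eq:zhang}, and the claim follows.

By (1) and the claim, $\Phi=+\infty$ on a dense set. The open sets $\{\Phi>j\}$, $j\in\NN$, are therefore dense, and $\{\Phi=+\infty\}$ is residual. Intersecting it with the residual set of generic points proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:galois} and of the Main Theorem]
By Theorem \ref{thm:family} with $\rho=0$ and Baire's theorem, there are generic $s,s'\in B$ such that the critical inequality fails for $(X_s,L_s)$ and holds for $(X_{s'},L_{s'})$. These two polarized manifolds are conjugate under $\Aut(\CC)$. This is part (2) of the Main Theorem, and part (1) is Theorem \ref{thm:positive}(2).

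Now multiply both polarizations, and all potentials, by $\delta_0$. The $\delta$-invariants become $1$, and the critical inequality becomes the lower boundedness of the twisted Ding functionals. This gives the corollary.
\end{proof}

\begin{remark}
The counterexamples above have transcendental moduli. We do not know whether the critical inequality holds for every polarized manifold defined over $\Qbar$. Neither Theorem \ref{thm:polya} nor Proposition \ref{prop:arith} uses \eqref{eq:cond}. What is missing in general is a substitute for Proposition \ref{prop:criterion}, particularly when the valuations computing $\delta$ move in families.
\end{remark}

\end{document}
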